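\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Kazhdan K\"ahler groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for nonpositively curved K\"ahler spaces, Kazhdan's property (T) does not force higher rank. In every complex dimension $n\ge3$ there is a compact K\"ahler orbifold whose universal cover is a CAT(0) complex manifold and whose fundamental group has property (T) and contains a rank one isometry. These groups are acylindrically hyperbolic, and they are fundamental groups of smooth projective surfaces. The proof uses harmonic maps. We show that the Bochner method on a compact Hermitian locally symmetric space of higher rank tolerates a non-removable singular divisor of small relative volume. Consequently property (T) survives arbitrary ramification along such a divisor, and every smooth family of curves over its complement is isotrivial.
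\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results and background}
An isometry of a CAT(0) space has \emph{rank one} if it has an axis that bounds no flat half-plane. Our principal result is the following.

\begin{theorem}[{\bf Kazhdan K\"ahler Groups of Rank One}]\label{main}
For every $n\ge3$ there is a compact K\"ahler orbifold $Y$ of complex dimension $n$, with orbifold fundamental group $\Lambda$, such that:
\begin{itemize}
\item[(i)] $\Lambda$ has property (T).
\item[(ii)] The universal cover of $Y$ is a complex manifold with a proper $\Lambda$-invariant CAT(0) metric, and $\Lambda$ contains a rank one isometry.
\item[(iii)] $\Lambda$ is the fundamental group of a smooth projective surface.
\end{itemize}
In particular, $\Lambda$ is acylindrically hyperbolic, and every countable group embeds in a quotient of $\Lambda$.
\end{theorem}

Theorem~\ref{main} comes from a general statement about ramification. Throughout the paper, $X$ is an irreducible bounded symmetric domain of rank at least two and complex dimension $n$, with Bergman metric $g$ and K\"ahler form $\omega$. We write $X=G/K$ with $G=\mathrm{Aut}(X)^0$, and $M=\Gamma\backslash X$, where $\Gamma$ is a torsion-free cocompact lattice in $G$. The \emph{density} of a reduced divisor $D\subset M$ is
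\[
\rho(D)=\frac{\vol_{2n-2}(D)}{\vol_{2n}(M)}.
\]

\begin{theorem}[{\bf Property (T) under Sparse Ramification}]\label{stable}
There is a constant $\epsilon_0>0$, depending only on $X$, with the following property. Let $Y$ be a compact connected K\"ahler orbifold, $f:Y\to M$ a holomorphic map, and $D\subset M$ a reduced divisor with $\rho(D)\le\epsilon_0$. Assume that $f^{-1}(M\setminus D)$ is a manifold and a finite covering space of $M\setminus D$. Then the orbifold fundamental group of $Y$ has property (T).
\end{theorem}

The degree of $f$, the ramification indices and the singularities of $D$ are unrestricted. Some bound on $\rho(D)$ is necessary, since every projective manifold has a ramified cover with positive first Betti number.

The method has two further applications. The first concerns groups of the kind that Toledo \cite{toledo} used to show that K\"ahler groups need not be residually finite.

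\begin{corollary}\label{complement}
Let $n\ge4$, and let $D_\ell\subset M_\ell$ be the totally geodesic divisor in the congruence quotient for $SO(n,2)$ defined in Section~\ref{sec:divisor}. If the level $\ell$ is large, then $\pi_1(M_\ell\setminus D_\ell)$ has property (T).
\end{corollary}

The second extends to sparse divisors, uniformly in the genus, a consequence of the superrigidity of mapping class groups (cf.\ \cite{FM}, \cite{hain}, \cite{DM}).

\begin{corollary}[{\bf Families of Curves}]\label{curves}
If $\rho(D)\le\epsilon_0$, then every holomorphic family of closed Riemann surfaces of genus at least two over a connected finite covering space of $M\setminus D$ is isotrivial.
\end{corollary}

The classical infinite K\"ahler groups with property (T) are lattices in Hermitian simple Lie groups of higher rank and their extensions by nilpotent groups. On the negatively curved side, complex hyperbolic lattices do not have property (T). Neither do the groups of the Mostow--Siu surfaces \cite{MS} or of ramified covers of ball quotients, because they act on complex hyperbolic space without a fixed point. This leads to the problem of whether a Kazhdan K\"ahler group can be negatively curved. One may ask for a word-hyperbolic example, or for a CAT(0) example of rank one.

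Theorem~\ref{main} settles the second question. It does not settle the first: our CAT(0) spaces contain flat planes. To our knowledge, no Kazhdan K\"ahler group was previously known to act geometrically on a CAT(0) space of rank one. Quotients of mapping class groups by high powers of Dehn twists are acylindrically hyperbolic \cite{DHS}, and they inherit property (T) whenever the mapping class group has it, but we know of no geometric CAT(0) action for them in large genus.

The spaces that we use are not new. Nonpositive curvature of branched covers goes back to Gromov \cite[4.4]{gromov}, higher rank examples were studied in \cite{FS} and \cite{stadler}, and our divisors are of the type considered in \cite{toledo}. The new point is that ramification can destroy higher rank and still preserve property (T).

Harmonic maps enter through the work of Mok \cite{mok95}, Korevaar--Schoen \cite{KS} and Shalom \cite{shalom}. If property (T) fails, there is a nonconstant equivariant harmonic map into a Hilbert space. Our strategy for excluding it has points in common with the proof of holomorphic rigidity of Teichm\"uller space by Daskalopoulos and Mese \cite{DM}, which builds on \cite{siu} and \cite{GS}; see \cite{BDM} for a later development. They control the order of a harmonic map along a singular set of codimension two so that the Bochner formula can be integrated across that set. They compensate for the lack of local compactness in the target by taking limits of pullback metrics instead of maps.

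In our setting we prove the following theorem, which is the analytic input for all the results above. The terms are explained in Definition~\ref{def}. The basic example of a seminegative form is $|\alpha|^2$, where $\alpha$ is a holomorphic $1$-form with values in a flat Hilbert bundle, and such a form is tame if $\alpha$ has at most simple poles.

\begin{theorem}[{\bf Gap Theorem}]\label{gap}
There is a constant $\epsilon_0>0$, depending only on $X$, such that if $\rho(D)\le\epsilon_0$, then every tame seminegative form on $M\setminus D$ vanishes.
\end{theorem}

\subsection{The main technical points}
Two obstacles have to be overcome.

\medskip
{\sc Obstacle 1: The singular set is not removable.}
In \cite{GS} and \cite{DM} the harmonic map is Lipschitz, and the error made by cutting off the singular set tends to zero. Along a divisor of ramification index $m$, our map may have order $1/m$ with respect to $g$. The usual boundary term then diverges, and nothing obviously prevents the energy from concentrating near $D$.

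We therefore work with the \emph{logarithm} of a directional energy density. As in Mok's proof of Hermitian metric rigidity \cite{mok87}, this function is subharmonic along discs of zero bisectional curvature. The order of the pole is bounded independently of $m$. Hence the error caused by $D$ is bounded by the volume of $D$, however the energy is distributed. Testing against a bounded function of the logarithm, in the spirit of Moser's proof of the Harnack inequality, and using a spectral gap, we find that the energy density is nearly constant on most of $M$.

\medskip
{\sc Obstacle 2: The maps need not converge.}
When $\rho(D)\to0$, the lattice and the target vary, and the target may be infinite dimensional. We keep only the pullback forms. The curvature condition that they inherit can be written as a \emph{linear} differential inequality, so it passes to weak limits. The limit is the Bergman metric, which violates this inequality in rank at least two.

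\subsection{Plan of the paper}
Section~\ref{sec:domain} collects the facts about $X$ that we need, and Section~\ref{sec:forms} introduces seminegative forms. The Key Technical Lemma and the Gap Theorem are proved in Section~\ref{sec:key}. Section~\ref{sec:harmonic} deduces Theorem~\ref{stable} and Corollary~\ref{curves}. Section~\ref{sec:orbifolds} describes the orbifolds and finds a rank one isometry. Section~\ref{sec:end} completes the proofs of Theorem~\ref{main} and Corollary~\ref{complement}.

\section{Bounded symmetric domains of higher rank}\label{sec:domain}

\subsection{The null disc}
We refer to \cite{wolf} for the structure theory used here. Let $o\in X$ be the point fixed by $K$. The space $T=T_o^{1,0}X$ is an irreducible $K$-module. Let $\gamma_1$ be the highest noncompact root and $\gamma_2$ the next member of a maximal strongly orthogonal set of positive noncompact roots. Let $v,w\in T$ be unit root vectors for $\gamma_1,\gamma_2$.

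By the polydisc theorem, $v$ and $w$ are tangent to the two factors of a totally geodesic holomorphic bidisc $\Delta\times\Delta\subset X$, with $o=(0,0)$. The root $\gamma_2$ defines a closed connected subgroup $S\subset G$, locally isomorphic to $SU(1,1)$. It acts trivially on the first factor and transitively on the second. Thus
\begin{equation}\label{field}
a\cdot o\longmapsto a_*v\qquad(a\in S)
\end{equation}
is a well-defined \emph{holomorphic} vector field along $\{0\}\times\Delta$. It is the restriction of a constant vector field in the Harish-Chandra coordinates of $X$.

For a Hermitian form $h$ we write $h(\xi)=h(\xi,\xi)$, and $\tr h$ denotes the trace with respect to $g$. The measure $dk$ is the Haar probability measure on $K$.

\begin{lemma}\label{orbit}
\begin{itemize}
\item[(i)] The function $h\mapsto\int_K|h(kv)|\,dk$ is a norm on the Hermitian forms on $T$.
\item[(ii)] If $h\ge0$, then $h(kv)\ge\frac1{2n}\tr h$ on a subset of $K$ of measure at least $\frac1{2n}$.
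\item[(iii)] The integrals $\int_K\big|\log(h(kv)/\tr h)\big|\,dk$ are uniformly bounded over all nonzero $h\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $h$ vanishes on $Kv$. Since $v$ is a highest weight vector, $K_\C v=\C^*Kv$. The function $h(av,bv)$ on $K_\C\times K_\C$ is holomorphic in $a$, antiholomorphic in $b$, and zero on the diagonal. It is therefore identically zero. As $Kv$ spans $T$, this proves (i).

By Schur's lemma the mean of $h(kv)$ is $\frac1n\tr h$, while $0\le h(kv)\le\tr h$. This gives (ii).

For (iii), note that $h(kv)\ge\frac1n\tr h\cdot|\langle kv,u\rangle|^2$ for a unit top eigenvector $u$ of $h$. The functions $k\mapsto\langle kv,u\rangle$ with $|u|=1$ form a compact set of nonzero elements in a finite dimensional space of real analytic functions on the connected group $K$. Hence the logarithms of their moduli are bounded in $L^1(K)$.
\end{proof}

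The curvature tensor of a K\"ahler manifold defines a Hermitian form on $T^{1,0}\otimes T^{1,0}$ by
\[
\mathcal R(a\otimes c,\,b\otimes d)=R(a,\bar b,c,\bar d).
\]
Our sign convention is that $R(a,\bar a,a,\bar a)$ has the sign of the holomorphic sectional curvature. The next fact goes back to Calabi and Vesentini \cite{CV}.

\begin{lemma}\label{indefinite}
The form $\mathcal R$ of $X$ is not semidefinite.
\end{lemma}

\begin{proof}
Up to a nonzero constant factor, $R(a,\bar b,c,\bar d)=\langle[[a,\bar b],c],d\rangle$. Since $\gamma_1\perp\gamma_2$, we have $\mathcal R(w\otimes v,w\otimes v)=0$. If $\mathcal R$ were semidefinite, it would follow that $[[w,\bar b],v]=0$ for all $b\in T$.

As $X$ is irreducible, the restricted root theorem provides a positive noncompact root $\beta$ whose projection to the span of the strongly orthogonal roots is $\frac12(\gamma_1+\gamma_2)$. Then $\gamma_2-\beta$ is a compact root having negative inner product with $\gamma_1$. So $\gamma_1+\gamma_2-\beta$ is a root, and $[[w,\bar b],v]\ne0$ for a root vector $b$ of $\beta$.
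\end{proof}

\subsection{A Poincar\'e inequality along null discs}
Give $\Delta=\{0\}\times\Delta$ the induced metric, and let $\Delta_1$ be the disc of radius $1$ about $o$. Let $\nu$ be the normalized restriction of the Haar measure of $S$ to $\{a\in S:a\cdot o\in\Delta_1\}$. It is invariant under inversion, and it projects to normalized area on $\Delta_1$. Let $Z=\Gamma\backslash G$, with its invariant probability measure $dx$.

\begin{lemma}\label{poincare}
There is a constant $C$, depending only on $X$, such that every real $F\in L^2(Z)$ with median $0$ satisfies
\[
\int_ZF^2\,dx\le C\int_Z\int_S\big(F(x)-F(xa)\big)^2\,d\nu(a)\,dx.
\]
\end{lemma}

\begin{proof}
By a theorem of Cowling \cite{cowling}, there is an integer $r=r(G)$ such that $\pi^{\otimes r}$ is weakly contained in the regular representation for every unitary representation $\pi$ of $G$ without invariant vectors. Take $\pi=L^2_0(Z)$. Then the restriction of $(\pi\otimes\bar\pi)^{\otimes r}$ to $S$ is weakly contained in the regular representation $\lambda_S$. As in \cite{nevo}, Jensen's inequality gives, for a unit vector $F_0$,
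\[
|\langle\pi(\nu)F_0,F_0\rangle|^{2r}\le\int_S|\langle\pi(a)F_0,F_0\rangle|^{2r}\,d\nu(a)\le\|\lambda_S(\nu)\|.
\]
The last norm is less than $1$, because $S$ is not amenable and $\nu$ is absolutely continuous with generating support. So the double integral in the lemma dominates a fixed multiple of the variance of $F$. A median differs from the mean by at most the standard deviation, whence $\int F^2\le2\,\mathrm{Var}(F)$.
\end{proof}

\section{Seminegative forms}\label{sec:forms}

\subsection{Pullback forms}
Given $D\subset M$, fix a section $s$ of $\mathcal O(D)$ that defines $D$, and a smooth Hermitian metric on $\mathcal O(D)$.

\begin{definition}\label{def}
A smooth Hermitian form $h\ge0$ on the holomorphic tangent bundle of a complex $n$-manifold is \emph{seminegative} if, in every holomorphic chart and for all local holomorphic vector fields $\xi_1,\dots,\xi_n$,
\begin{equation}\label{nakano}
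\sum_{i,j}\frac{\partial^2}{\partial z_i\partial\bar z_j}\,h(\xi_i,\xi_j)\ge0.
\end{equation}
A seminegative form on $M\setminus D$ is \emph{tame} if $|s|^2\tr h$ is bounded near each smooth point of $D$.
\end{definition}

Condition \eqref{nakano} is the formulation of Nakano seminegativity used for singular metrics in \cite{raufi}. It is preserved by sums and by multiplication by positive constants.

For holomorphic sections $\sigma_i$ of a Hermitian holomorphic vector bundle with Chern curvature $R$, the Bochner formula reads
\begin{equation}\label{bochner}
\sum_{i,j}\frac{\partial^2}{\partial z_i\partial\bar z_j}\langle\sigma_i,\sigma_j\rangle
=\Big|\sum_i\nabla_i\sigma_i\Big|^2-\sum_{i,j}R(\partial_i,\bar\partial_j,\sigma_i,\bar\sigma_j).
\end{equation}

\begin{lemma}\label{examples}
\begin{itemize}
\item[(i)] If $\alpha$ is a holomorphic $1$-form with values in a flat unitary Hilbert bundle, then $h(\xi)=|\alpha(\xi)|^2$ is seminegative.
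\item[(ii)] The pullback of the Weil--Petersson metric by a holomorphic map into Teichm\"uller space is seminegative.
\item[(iii)] The Bergman metric is not seminegative on any nonempty open subset of $X$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), apply \eqref{bochner} to $\sigma_i=\alpha(\xi_i)$.

For (ii), it suffices by \eqref{bochner} to recall why $\mathcal R\le0$ for the Weil--Petersson metric (cf.\ \cite{LSYY}). Let $U=\sum u^{ik}\mu_i\otimes\mu_k$, where the $\mu_i$ are harmonic Beltrami differentials, and put $U(p,q)=\sum u^{ik}\mu_i(p)\mu_k(q)$. By the curvature formula of \cite{wolpert}, $\mathcal R(U,U)$ is a negative multiple of
\[
\iint\mathcal K(p,q)\,|U(p,q)+U(q,p)|^2\,dA(p)\,dA(q),
\]
where $\mathcal K$ is the positive symmetric kernel of $(2-\triangle)^{-1}$.

For (iii), apply \eqref{bochner} to holomorphic vector fields with arbitrary values and vanishing covariant derivatives at one point. Seminegativity would give $\mathcal R\le0$, contrary to Lemma~\ref{indefinite}.
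\end{proof}

\subsection{Behavior near the singular set}
In the next lemma we allow a plurisubharmonic function to be identically $-\infty$.

\begin{lemma}\label{psh}
Let $h$ be seminegative on $M\setminus D$.
\begin{itemize}
\item[(i)] For every local holomorphic vector field $\xi$, the function $\log h(\xi)$ is plurisubharmonic. So is $\log\sum_ih(\partial_i)$ in every chart.
\item[(ii)] If $\tr h\in L^1(M)$, then $h$ is tame.
\item[(iii)] If $h$ is tame and not identically zero, then $|s|^2\tr h$ is bounded and $\log\tr h\in L^1(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
In \eqref{nakano} take $\xi_i=c_ie^{p}\xi$, with constants $c_i$ and a holomorphic function $p$. We find that $|e^p|^2h(\xi)$ is plurisubharmonic for every $p$. This is the standard criterion for plurisubharmonicity of $\log h(\xi)$, and it is preserved by sums. This proves (i).

Near a smooth point of $D$, choose coordinates in which $D=\{z_1=0\}$. For a fixed small $r$, the polydisc about $z$ with radii $(|z_1|/2,r,\dots,r)$ misses $D$. The mean value inequality for $\sum h(\partial_i)$ gives $\tr h=O(|z_1|^{-2})$, which is (ii).

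For (iii), let $s_0$ be a local defining function of $D$. The plurisubharmonic function $\log(|s_0|^2\sum h(\partial_i))$ is locally bounded above along the smooth part of $D$, so it extends across that part. The singular part has complex codimension at least two, and plurisubharmonic functions always extend across such analytic sets \cite{GR}. The extensions are locally bounded above. Since $M$ is connected and $h\not\equiv0$, none of them is identically $-\infty$. Hence they are locally integrable.
\end{proof}

\section{Proof of the Gap Theorem}\label{sec:key}

In this section $C$ denotes a constant that depends only on $X$ and may change from line to line. Define
\[
\Psi(t)=\int_0^t(1+|\tau|)^{-3/4}\,d\tau,\qquad
\chi(t)=\int_{-\infty}^t(1+|\tau|)^{-3/2}\,d\tau.
\]
Then $0\le\chi\le4$, and $\Psi(t)^2$ is comparable to $\min(t^2,|t|^{1/2})$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
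(\Psi(t)-\Psi(t'))^2\le(\chi(t)-\chi(t'))(t-t').
\end{equation}

\subsection{The Key Technical Lemma}
Each $x\in Z$ determines a unit tangent vector $x_*v$ of $M$.

\begin{lemma}[{\bf Key Technical Lemma}]\label{key}
Let $h\not\equiv0$ be a tame seminegative form on $M\setminus D$. After multiplying $h$ by a positive constant, the function $\varphi(x)=\log h(x_*v)$ satisfies
\[
\int_Z\Psi(\varphi)^2\,dx\le C\rho(D).
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{orbit}(iii) and \ref{psh}(iii), $\varphi\in L^1(Z)$. Scale $h$ so that $0$ is a median of $\varphi$.

Write $dd^c=\frac i{2\pi}\partial\bar\partial$, and let $\Theta$ be the Chern form of $\mathcal O(D)$, so that $dd^c\log|s|^2=-\Theta$ off $D$. For $\eta>0$ put
\[
\varphi_\eta=\varphi+\log\frac{|s|^2}{|s|^2+\eta},\qquad
\Theta_\eta=\Theta+dd^c\log(|s|^2+\eta).
\]
The function $\varphi_\eta$ is integrable and bounded above. It converges to $\varphi$ almost everywhere as $\eta\to0$.

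\medskip
{\sc Claim 1.} $\limsup_{\eta\to0}\int_M|\Theta_\eta|\le C\vol(D)$.

\medskip
Since $t\mapsto\log(e^t+\eta)$ is convex, we have
\[
\Theta_\eta\ge\Theta'_\eta:=\frac{\eta}{|s|^2+\eta}\,\Theta.
\]
By dominated convergence, $\Theta_\eta'\to0$ in $L^1$. The norm of a semipositive form is controlled by its trace, and $\Theta_\eta$ is Poincar\'e dual to $D$. Therefore
\[
\int_M|\Theta_\eta|\le C\int_M(\Theta_\eta-\Theta'_\eta)\wedge\omega^{n-1}+o(1)=C\int_D\omega^{n-1}+o(1).
\]

\medskip
{\sc Claim 2.} There is a function $e_\eta\ge0$ on $Z$ such that
\begin{equation}\label{submean}
\varphi_\eta(x)-\int_S\varphi_\eta(xa)\,d\nu(a)\le e_\eta(x)
\end{equation}
almost everywhere, and $\int_Ze_\eta\le\frac{C}{\vol(M)}\int_M|\Theta_\eta|$.

\medskip
Let $x$ lie over $M\setminus D$, with $\varphi(x)$ finite. The holomorphic disc
\[
\iota_x:\Delta\to M,\qquad \iota_x(\zeta)=x\cdot(0,\zeta),
\]
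meets $D$ in a discrete subset of $\Delta$. By \eqref{field}, the formula $u(a\cdot o)=\varphi_\eta(xa)$ defines a function on $\Delta$. By \eqref{field} and Lemma~\ref{psh}(i), it satisfies
\[
dd^cu\ge-\iota_x^*\Theta_\eta
\]
away from $\iota_x^{-1}(D)$. Since $u$ is bounded above and $\Theta_\eta$ is smooth, the inequality extends to all of $\Delta$.

Let $\mathcal G\ge0$ be the Green function of $\Delta_1$ with pole at $o$. Green's formula on concentric discs gives \eqref{submean} with
\[
e_\eta(x)=C\int_{\Delta_1}\mathcal G(\zeta)\,|\Theta_\eta|(\iota_x(\zeta))\,dA(\zeta).
\]
For fixed $\zeta$, the map $x\mapsto\iota_x(\zeta)$ takes $dx$ to the normalized volume of $M$. As $\mathcal G$ is integrable, Claim 2 follows.

\medskip
Now multiply \eqref{submean} by $\chi(\varphi_\eta(x))\in[0,4]$ and integrate. The distribution of the pair $(x,xa)$ is symmetric, so we obtain
\[
\frac12\iint\big(\chi(\varphi_\eta(x))-\chi(\varphi_\eta(xa))\big)\big(\varphi_\eta(x)-\varphi_\eta(xa)\big)\,d\nu\,dx\le4\int_Ze_\eta.
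\]
By \eqref{cs}, the two claims and Fatou's lemma,
\[
\iint\big(\Psi(\varphi(x))-\Psi(\varphi(xa))\big)^2\,d\nu\,dx\le C\rho(D).
\]
The function $\Psi(\varphi)$ lies in $L^2(Z)$ and has median $0$. Lemma~\ref{poincare} finishes the proof.
\end{proof}

\subsection{The limit of the pullback forms}

\begin{proof}[Proof of Theorem~\ref{gap}]
Suppose that there are quotients $M_j=\Gamma_j\backslash X$, divisors $D_j$ with $\rho_j:=\rho(D_j)\to0$, and nonzero tame seminegative forms $h_j$ on $M_j\setminus D_j$. Normalize $h_j$ as in Lemma~\ref{key}. Let $\tilde D_j\subset X$ be the preimage of $D_j$, let $B_r$ be the ball of radius $r$ about $o$, and let $G_r=\{a\in G:a\cdot o\in B_r\}$.

\medskip
{\sc Step 1: Choice of a ball.}
If $xB_2$ meets $\tilde D_j$, then $\vol(\tilde D_j\cap xB_3)\ge1/C$ by Lelong's inequality. The mean of $\vol(\tilde D_j\cap xB_3)$ over $x\in\Gamma_j\backslash G$ equals $\vol(B_3)\rho_j$. So, for large $j$, the ball $xB_2$ misses $\tilde D_j$ for a set of $x$ of measure at least $\frac12$.

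By Lemma~\ref{key} and the invariance of $dx$, some $x_j$ in this set satisfies $\int_{G_2}\Psi(\varphi_j(x_ja))^2\,da\le C\rho_j$. Pull $h_j$ back to $B_2$ by $x_j$, and keep the name $h_j$. This is a seminegative form on all of $B_2$, and
\begin{equation}\label{local}
\int_{G_2}\Psi\big(\log h_j(a_*v)\big)^2\,da\longrightarrow0.
\end{equation}

\medskip
{\sc Step 2: A uniform bound.}
In Harish-Chandra coordinates, put $u_j=\log^+\sum_ih_j(\partial_i)$. This is a nonnegative subharmonic function on $B_2$. By Lemma~\ref{orbit}(ii) and \eqref{local}, the integrals $\int_{B_2}u_j^{1/2}$ are bounded. The local maximum estimate for nonnegative subharmonic functions holds with every positive exponent \cite[Theorem 4.1]{HL}, so
\[
\sup_{B_1}u_j\le C\Big(\int_{B_2}u_j^{1/2}\Big)^2.
\]
Thus the forms $h_j$ are uniformly bounded on $B_1$.

\medskip
{\sc Step 3: The limit.}
By \eqref{local}, $h_j(a_*v)\to1=g(a_*v)$ in measure on $G_1$. By Step 2 the convergence holds in $L^1(G_1)$. Lemma~\ref{orbit}(i) now shows that $h_j\to g$ in $L^1(B_1)$. Inequality \eqref{nakano} is linear in $h$, so it passes to the limit in the sense of distributions. Hence $g$ is seminegative on $B_1$, which contradicts Lemma~\ref{examples}(iii).
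\end{proof}

\section{Proof of Theorem~\ref{stable} and Corollary~\ref{curves}}\label{sec:harmonic}

From now on $\epsilon_0$ is the constant of Theorem~\ref{gap}. We use the following result of \cite{mok95}, \cite{KS} and \cite{shalom}: \emph{a finitely generated group without property (T) has an affine isometric action on a real Hilbert space with no almost fixed points.} This means that the maximal displacement of a point under a fixed finite generating set is bounded away from zero. The next lemma is the familiar Hodge theoretic step.

\begin{lemma}\label{hodge}
Let $N$ be a complete connected K\"ahler orbifold whose fundamental group is finitely generated and acts on a real Hilbert space with no almost fixed points. Suppose that there is a smooth equivariant map $u_0$ of finite energy. Then $N$ carries a nonzero square-integrable holomorphic $1$-form with values in a flat unitary Hilbert bundle.
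\end{lemma}

\begin{proof}
Let $E$ be the flat bundle defined by the linear part of the action. Let $\theta$ be the component of $du_0$ that is $L^2$-orthogonal to $\{d\sigma:\sigma\in C_c^\infty(E)\}$. It is closed and coclosed, hence smooth and harmonic.

If $\theta=0$, there are equivariant maps $u_0+\sigma_j$ with energy tending to zero. Fix a small ball in the regular part of the universal cover, and a connected relatively compact smooth domain containing its translates by the generators. By the Poincar\'e inequality on this domain, the averages of the maps over the ball are almost fixed points. So $\theta\ne0$.

The Laplacian of a K\"ahler metric preserves types, and square-integrable harmonic forms on a complete orbifold are closed. Hence $\theta^{1,0}$ is closed, and therefore holomorphic. It is nonzero because $\theta$ is real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
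Suppose that property (T) fails. Smooth equivariant maps exist by a partition of unity, and they have finite energy since $Y$ is compact. Lemma~\ref{hodge} gives a nonzero holomorphic form $\alpha$ on $Y$. For $p\in M\setminus D$ and $\xi\in T_p^{1,0}M$, put
\[
h(\xi)=\sum_{y\in f^{-1}(p)}\big|\alpha(df_y^{-1}\xi)\big|^2.
\]
This form is nonzero, and it is seminegative by Lemma~\ref{examples}(i). Let $\omega_\alpha$ be the smooth $(1,1)$-form on $Y$ associated with $|\alpha|^2$. Up to a constant factor,
\[
\int_{M\setminus D}\tr h=\int_Y\omega_\alpha\wedge f^*\omega^{n-1}<\infty.
\]
So $h$ is tame by Lemma~\ref{psh}(ii), contrary to Theorem~\ref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
Pull back the Weil--Petersson metric by the local classifying maps, and sum over the sheets of the covering. By Lemma~\ref{examples}(ii) we obtain a seminegative form $h$ on $M\setminus D$.

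Near a smooth point of $D=\{z_1=0\}$, the classifying maps lift to Teichm\"uller space on the Euclidean ball of radius $|z_1|/2$ about $z$. The holomorphic sectional curvature of the Weil--Petersson metric is bounded above by a negative constant \cite{wolpert}. So the Ahlfors--Schwarz lemma gives $\tr h=O(|z_1|^{-2})$, and $h$ is tame. By Theorem~\ref{gap}, $h=0$, and the classifying map is constant.
\end{proof}

\section{Branching along a totally geodesic divisor}\label{sec:orbifolds}

\subsection{The divisor}\label{sec:divisor}
Let $n\ge3$ and consider the quadratic form
\[
x_1^2+\dots+x_n^2-\sqrt2\,(x_{n+1}^2+x_{n+2}^2)
\]
over $\Z[\sqrt2]$. The space $X$ of its negative definite real $2$-planes is an irreducible bounded symmetric domain of rank two and complex dimension $n$. The Galois conjugate form is positive definite, so the group $\Gamma_1$ of integral points of $SO_0(n,2)$ is a cocompact lattice. For an integer $\ell\ge3$, its principal congruence subgroup $\Gamma_\ell$ is torsion-free.

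Let $e=(1,0,\dots,0)$. The planes orthogonal to $e$ form a totally geodesic complex hypersurface $X_e\subset X$. Let $D_\ell$ be its image in $M_\ell=\Gamma_\ell\backslash X$.

\begin{lemma}\label{sparse}
The set $D_\ell$ is a smooth connected divisor, and $\rho(D_\ell)\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
The stabilizer $\Gamma_{1,e}$ of $e$ acts cocompactly on $X_e$. Suppose that $\gamma\in\Gamma_\ell$ and that $\gamma X_e$ meets $X_e$. Then $e$ and $\gamma e$ lie in a positive definite subspace, so $c=\langle\gamma e,e\rangle$ satisfies $|c|\le1$. The Galois conjugate of $c$ satisfies the same bound. The norm of $c-1$ thus has absolute value at most $4$, and it is divisible by $\ell^2$. Hence $c=1$ and $\gamma e=e$. This shows that $D_\ell$ is embedded.

The density $\rho(D_\ell)$ is a constant multiple of $[\Gamma_1:\Gamma_{1,e}\Gamma_\ell]^{-1}$. This index is at least the number of residues modulo $\ell$ in the orbit $\Gamma_1e$. The orbit is infinite by the Borel density theorem, so this number tends to infinity.
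\end{proof}

\subsection{The orbifold}
Fix $\ell\ge3$ and $m\ge3$, and write $\Gamma,M,D$ for $\Gamma_\ell,M_\ell,D_\ell$. Let $Y$ be the orbifold with underlying space $M$ and isotropy $\Z/m$ along $D$. Where $D=\{z_1=0\}$, its charts are $(z_1^{1/m},z_2,\dots,z_n)$. For small $t>0$, the form $\omega+t\,dd^c|s|^{2/m}$ is an orbifold K\"ahler form.

We also equip the charts with the length metric pulled back from $g$. A cyclic branched cover of a convex ball in a nonpositively curved manifold, along a totally geodesic submanifold of codimension two, is CAT(0) (\cite[4.4]{gromov}; see also \cite{allcock}). A complete orbihedron with CAT(0) charts is developable, and its universal cover is CAT(0) \cite[III.$\mathcal G$.2.15]{BH}. Therefore the universal cover $\tilde Y$ is a complex manifold with a proper CAT(0) metric, on which $\Lambda=\pi_1^{\mathrm{orb}}(Y)$ acts properly and cocompactly.

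There is a surjection $\Lambda\to\Gamma$, with kernel $W$, and an equivariant length-preserving map
\[
\pi:\tilde Y\to X=W\backslash\tilde Y.
\]
It is a covering away from the translates of $X_e$.

At a branch point $y$, the tangent cone of $\tilde Y$ is $V\times\mathcal C$. Here $V$ is the tangent space of the branch locus and $\mathcal C$ is the Euclidean cone of angle $2\pi m$. The stabilizer of $y$ lies in $W$ and rotates $\mathcal C$ by the multiples of $2\pi$. Short geodesics issuing from $y$ are lifts of geodesics issuing from $\pi(y)$.

\subsection{A rank one isometry}

\begin{proposition}\label{rankone}
The group $\Lambda$ contains a rank one isometry of $\tilde Y$.
\end{proposition}

\begin{proof}
{\sc Step 1: A periodic flat transverse to $X_e$.}
Identify the tangent space of $X$ at a point of $X_e$ with $\R^n\otimes\R^2$, so that $X_e$ is tangent to $e_1^\perp\otimes\R^2$. Let $f_1,f_2$ be an orthonormal basis of $\R^2$. The vectors $(e_1+e_2)\otimes f_1$ and $(e_1-e_2)\otimes f_2$ span a flat that meets $X_e$ transversally.

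Transversality is an open condition, and the flats with compact image in $M$ are dense among all flats \cite[\S8]{mostow}. So there is a flat $F$, with cocompact stabilizer in $\Gamma$, that meets $X_e$ transversally at a point $p$. By Bieberbach's theorem, some $\gamma\in\Gamma$ translates $F$ in a regular direction. Let $c\subset F$ be the axis of $\gamma$ through $p$.

\medskip
{\sc Step 2: The lift.}
The translates of $X_e$ are disjoint, totally geodesic and locally finite, and none of them contains $c$. So the segment $[p,\gamma p]$ meets them in finitely many points. It therefore lifts to a segment $\tilde c$ in $\tilde Y$, joining branch points $y_0$ and $y$. Choose $\lambda\in\Lambda$ over $\gamma$ with $\lambda y_0=y$.

Let $b^-$ and $b^+$ be the unit vectors at $y$ that point along $\tilde c$ and along $\lambda\tilde c$. Their $\mathcal C$-components are nonzero and project to opposite normal vectors in $X$. The angle between these components is thus an odd multiple of $\pi$. After composing $\lambda$ with an element of the stabilizer of $y$, we may assume that it equals $3\pi$ on one side. On the other side it equals $(2m-3)\pi\ge3\pi$.

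The path $A=\bigcup_{j\in\Z}\lambda^j\tilde c$ projects to the geodesic $c$ at unit speed. Since $\pi$ is $1$-Lipschitz, $A$ is a geodesic, and hence an axis of $\lambda$.

\medskip
{\sc Step 3: There is no flat half-plane.}
Suppose that $A$ bounds a flat half-plane $P$. The tangent cone of $P$ at $y$ is a flat half-plane in $V\times\mathcal C$. Join two of its interior points, close to $b^-$ and to $b^+$, by a segment. This segment avoids the origin. Its $\mathcal C$-component is a geodesic between points at angular distance greater than $\pi$, so it passes through the vertex of $\mathcal C$. Hence $P$ has a unit tangent vector $b$ that lies in $V$.

Let $\vartheta\in(0,\pi)$ be the angle between $b$ and $b^+$. Since $b\in V$, their projections to $X$ also make the angle $\vartheta$. Consider a small triangle in $P$ with vertex $y$ and sides along $b$ and $b^+$. These two sides project to geodesic segments in $X$. The distance between their far endpoints is at most the Euclidean value because $\pi$ is $1$-Lipschitz, and at least that value because $X$ is CAT(0). So the projected segments span a flat triangle \cite[II.2.9]{BH}.

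A regular vector is tangent to a unique maximal flat. The projection of $b$ is therefore tangent to $F$. It is also tangent to $\gamma X_e$. But $F=\gamma F$ and $\gamma X_e$ are transverse at $\gamma p$ and have complementary dimensions. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{complement}}\label{sec:end}

By Lemma~\ref{sparse} we may take $\ell$ so large that $\rho(D)\le\epsilon_0$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Y$ be the orbifold of Section~\ref{sec:orbifolds}. Part (i) is Theorem~\ref{stable}, applied to the natural map $Y\to M$. Part (ii) was proved in Section~\ref{sec:orbifolds}.

For (iii) we use a standard argument with linear sections, as in \cite{toledo}. Let $L$ be the orbifold line bundle $\mathcal O(\frac1mD)$ on $Y$, and form the $\mathbb P^3$-bundle
\[
Q=\mathbb P(L^{\oplus2}\oplus\mathcal O^{\oplus2}).
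\]
Its orbifold fundamental group is $\Lambda$, and its underlying space is a projective variety. Its orbifold points form two lines in each fiber over $D$, so they have complex codimension three. Their complement $Q^0$ is a smooth quasiprojective variety with $\pi_1(Q^0)=\Lambda$. A general linear section of dimension two of the underlying space of $Q$ lies in $Q^0$ and is smooth. By the Lefschetz theorem for smooth quasiprojective varieties \cite[II.1.2]{GM}, its fundamental group is $\Lambda$.

Finally, a group that acts properly on a proper CAT(0) space with a rank one isometry is virtually cyclic or acylindrically hyperbolic (\cite{sisto}, \cite{osin}). The first case is excluded because $\Lambda$ surjects onto $\Gamma$. Every countable group embeds in a quotient of an acylindrically hyperbolic group \cite{DGO}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{complement}]
Let $U$ be a punctured tubular neighborhood of $D$. Then $\pi_1(U)$ is a central extension of $\pi_1(D)$ by $\Z$. As $n\ge4$, the group $\pi_1(D)$ is a lattice in the simple group $SO_0(n-1,2)$ of rank two, so it has property (T).

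The canonical bundles of $M$ and $D$ are the $n$th and $(n-1)$st powers of the ample tautological line bundle. By adjunction, the normal bundle of $D$ has nonzero real Chern class. The Gysin sequence then gives $H^1(U,\R)=0$. A central extension of a Kazhdan group is Kazhdan if its abelianization is finite \cite[Theorem 1.7.11]{BHV}. Hence $\pi_1(U)$ has property (T).

Suppose that $\pi_1(M\setminus D)$ does not, and take an action on a Hilbert space with no almost fixed points. The image of $\pi_1(U)$ fixes a point. So there is a smooth equivariant map that is locally constant near $D$.

Give $M\setminus D$ a complete K\"ahler metric $\omega'\ge\omega$, for example one of Poincar\'e type. The map has finite energy, so Lemma~\ref{hodge} gives a nonzero holomorphic form $\alpha$ with
\[
\int\omega_\alpha\wedge\omega^{n-1}\le\int\omega_\alpha\wedge(\omega')^{n-1}<\infty.
\]
By Lemmas~\ref{examples}(i) and \ref{psh}(ii), the form $|\alpha|^2$ is seminegative and tame. This contradicts Theorem~\ref{gap}.
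\end{proof}

\end{document}
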